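# The Alexander–Orbach conjecture fails below the upper critical dimension for hierarchical long-range percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study critical long-range Bernoulli percolation with kernel $\|u-v\|^{-d-\alpha}$ on Dyson's hierarchical lattice $\mathbb H^d_L$. Its upper critical dimension is $3\alpha$. For every $\alpha\in(d/3,d)$ we prove that the upper and lower spectral dimensions of the incipient infinite cluster are almost surely $1+\alpha/d+O(\log\log L/\log L)$. For large $L$ they therefore exceed the Alexander–Orbach value $4/3$. We also determine the resistance and chemical-distance exponents to the same accuracy.

## 1. Introduction

Alexander and Orbach [1] conjectured that the incipient infinite cluster (IIC) of critical percolation has spectral dimension $4/3$. This has long been expected to fail below the upper critical dimension [2]. We prove that it fails in a translation-invariant model.

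### 1.1 Model and results

Let $\mathbb H^d_L=\bigoplus_{i\ge1}(\mathbb Z/L\mathbb Z)^d$. Put $\|u-v\|=L^m$, where $m$ is the last coordinate in which $u$ and $v$ differ. Let $\Lambda_n$ be the subgroup formed by the first $n$ coordinates. Its cosets are the *$n$-blocks*.

For every $m\ge1$, join each pair of distinct vertices in a common $m$-block by an independent Poisson number of *level-$m$ edges*, with mean $\beta_m=\beta L^{-(d+\alpha)m}$. Add loops with half this mean. Deleting loops and merging parallel edges gives Bernoulli percolation with kernel proportional to $\|u-v\|^{-d-\alpha}$, normalised as in [13]. Unless stated otherwise, $\beta$ is the critical value $\beta_c$.

Following [10], an *IIC measure* is any weak limit point of $\mathbb P_z=\mathbb P(\,\cdot\mid0\leftrightarrow z)$ as $\|z\|\to\infty$. We show below that the cluster of $0$ is then infinite and locally finite. Let $p_t(u,v)$ be the transition probability of simple random walk on this simple graph, divided by $\deg v$.

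**Theorem 1.** For every $a\in(1/3,1)$ there are $N_0$ and $C$ with the following property. Let $\alpha=ad$ and $N=L^d\ge N_0$, and put $\delta_N=C\log\log N/\log N$. Then, under every IIC measure, almost surely
$$1+\frac\alpha d-\delta_N\le\liminf_{t\to\infty}\frac{-2\log p_{2t}(0,0)}{\log t}\le\limsup_{t\to\infty}\frac{-2\log p_{2t}(0,0)}{\log t}\le1+\frac\alpha d+\delta_N .$$
In particular, the Alexander–Orbach conjecture fails for every $\alpha\in(d/3,d)$ and all sufficiently large $L$.

This range of $\alpha$ is the whole low-dimensional regime, since there is no phase transition for $\alpha\ge d$. The value $1+\alpha/d$ equals $4/3$ exactly at the upper critical dimension. We do not claim that the two limits coincide for fixed $L$, and we make no claim for small $L$ or for $\mathbb Z^d$.

Throughout, put
$$\ell=\log N,\qquad\varepsilon=N^{-(1-a)/2},\qquad M=\varepsilon N=N^{(1+a)/2},\qquad h=\lceil1/\varepsilon\rceil .$$
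Thus $\beta_m=\beta M^{-2m}$ and $\varepsilon^2N=N^a$. The assumption $a>1/3$ says that $\varepsilon^3N$ is a positive power of $N$. We always take $N$ large. Constants $c,C$ depend only on $a$, whereas constants in $\lesssim$ and $\asymp$ may also depend on $N$.

An *$n$-cluster* is a component of the multigraph of edges of level at most $n$. Let $K_n$ be the $n$-cluster of $0$, with graph distance $\rho_n$ and effective resistance $R_n$. Under $\mathbb P_n^*$, bias $K_n$ by its number of vertices $|K_n|$ and choose $U$ uniformly in $K_n$.

**Theorem 2.** With $A_+=C\ell^3/\varepsilon$ and $A_-=C\varepsilon$,
$$\mathbb E_n^*[1+\rho_n(0,U)]\lesssim A_+^n,\qquad\mathbb E_n^*\Big[\frac1{1+R_n(0,U)}\Big]\lesssim A_-^n .$$

Since $R_n\le\rho_n$, typical resistances and chemical distances at scale $r=L^n$ both lie between $r^{(d-\alpha)/2-o(1)}$ and $r^{(d-\alpha)/2+o(1)}$, where $o(1)\to0$ as $L\to\infty$.

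### 1.2 Previous results

- **High dimensions.** Kozma and Nachmias [14] proved the conjecture in high dimensions, which by [7] includes $\mathbb Z^d$ for $d\ge11$. Heydenreich, van der Hofstad and Hulshof [9] proved it for spread-out long-range percolation with $d>3\min(\alpha,2)$.
- **The plane.** Đanković, Markering, Miller and Yuan [6] obtained the scaling limit of the walk on critical clusters. Whether the spectral dimension is $4/3$ remains open.
- **Edge-substitution fractals.** Hambly and Kumagai [8] found a value other than $4/3$ for a specially weighted diffusion on the critical cluster of the diamond lattice. Neroli [17, 18] treated unit resistances and disproved the analogous conjecture on many such fractals. These are also called hierarchical lattices, but they are not transitive, and each cell meets the rest of the graph in only two vertices.
- **The present model.** Hutchcroft [12, 13] determined the two-point function and the cluster-volume exponents. Those results do not determine the intrinsic geometry.

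To my knowledge, Theorem 1 is the first disproof of the Alexander–Orbach value for the IIC of Bernoulli percolation on a transitive weighted graph.

### 1.3 Method and quoted facts

We use the idea of [17, §4.1]. There the critical cluster is a random coarse network with cells substituted into it. One averages over the cells inside a variational principle and controls $\mathbb E R$ and $\mathbb E[1/R]$ together.

Here a cell has many terminals, but they are independent and uniform, so averaging still gives linear recursions (Section 3). The coarse network is not known in advance. We show that criticality forces it to be a barely supercritical random graph, with mean offspring $1+\Theta(\varepsilon)$, at every scale (Section 4). Erdős–Rényi approximations for large $L$ go back to Dawson and Gorostiza [5].

Write $\tau(u,v)=\mathbb P(u\leftrightarrow v)$, let $K(z)$ be the cluster of $z$, and let $K=K(0)$. We use three results of Hutchcroft.

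**(F1)** [12] $\tau(u,v)\asymp\|u-v\|^{\alpha-d}$ for $u\ne v$.

**(F2)** [13] For $1/3<a<1$,
$$\mathbb E|K_n|\asymp N^{an},\qquad\mathbb E|K_n|^2\asymp N^{an}M^n,\qquad\mathbb P(|K|\ge k)\asymp k^{-(1-a)/(1+a)}.$$

**(F3)** [11, Theorem 2.2] For finite $\Lambda$, let $m_\Lambda$ be the least integer $m$ with $\mathbb P(\max_z|K(z)\cap\Lambda|\ge m)\le1/e$. For every vertex $z$ and $s\ge1$,
$$\mathbb P(|K(z)\cap\Lambda|\ge sm_\Lambda)\le e^{1-s/9}\,\mathbb P(|K(z)\cap\Lambda|\ge m_\Lambda).$$

## 2. One renormalisation step

For a finite family $x=(x_i)$ of positive weights, let $G(x)$ have independent Poisson$(x_ix_j/N)$ numbers of edges between distinct $i,j$, and Poisson$(x_i^2/2N)$ loops at $i$. Write $\rho$ for its graph distance. The weight of a set is the sum of its weights. Let $y$ range over the component weights, and put $Q=\sum y^2$. The *output* is the family $x'=(y/M)$.

Give each $n$-cluster $\Gamma$ the weight $|\Gamma|\sqrt{N\beta_{n+1}}$, and contract the $n$-clusters in an $(n+1)$-block. Given the lower levels, the level-$(n+1)$ edges form $G(x)$, where the *input* $x$ consists of the weights in the $N$ sub-blocks. The weights of the $(n+1)$-clusters are the output. Given $G(x)$, the endpoints of its edges are independent and uniform in their clusters.

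Define
$$\sigma_p=\frac1N\sum x_i^p,\qquad S(x)=\sum x_i^2,\qquad\Phi(x)=\min\Big\{\sum_{i\in A}x_i:\ \sum_{i\notin A}x_i^2\le\frac12\Big\}.$$
Note that $S\le\Phi^2+1/2$.

We use three standard tools.

- *Mecke's formula* for sums over the edges of a Poisson multigraph.
- *Path counting.* The expected sum of $x_j$ over self-avoiding paths of length $r$ from $i$, with $j$ the endpoint, is at most $x_i\sigma_2^r$.
- *Branching domination.* Breadth-first search is dominated by the branching process in which an individual of weight $w$ has Poisson$(wx_j/N)$ children of type $j$.

**Lemma 3.** Suppose $\sigma_2\le1-\gamma$, $\sigma_3\le3$, $0<\kappa\le\gamma/6$ and $\kappa\max x_i\le1$. Put $\theta=\gamma\kappa/2$.

(a) Add further vertices of total weight $T$, and let $Y$ be the total weight of the components meeting them. Then $\mathbb Ee^{\theta Y}\le e^{\kappa T}$.

(b) In $G(x)$, for every $u>0$, $\ \mathbb E\exp\big(\theta\sum_y\min(y,y^2/u)\big)\le e^{\kappa N/u}$.

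*Proof.* Since $e^z-1\le z+z^2$ on $[0,1]$,
$$\frac1N\sum x_j(e^{\kappa x_j}-1)\le\kappa(1-\gamma)+3\kappa^2\le\kappa-\theta.\tag{1}$$
Suppose the bound in (a) holds, for all $T$, for the branching process truncated at generation $r$. This is clear for $r=0$. With one more generation the expectation is at most $\exp(\theta T+\frac TN\sum x_j(e^{\kappa x_j}-1))\le e^{\kappa T}$. This proves (a).

For (b), put $g(y)=e^{\theta\min(y,y^2/u)}-1$, so that $g(y)/y$ is increasing. If $Y_i$ is the weight of the component of $i$, then $\sum g(y)=\sum_ix_i\,g(Y_i)/Y_i$. Removing explored components makes $Y_i$ stochastically smaller. Hence the expected sum of $g(y_1)\cdots g(y_m)$ over ordered $m$-tuples of distinct components is at most $(\mathbb E\sum g(y))^m$. It follows that $\mathbb E\prod(1+g(y))\le\exp(\mathbb E\sum g(y))$.

By convexity, $g(y)\le(y/u)(e^{\theta y}-1)$. So (a) and (1) give $\mathbb E\sum g(y)\le u^{-1}\sum x_i(e^{\kappa x_i}-1)\le\kappa N/u$. ∎

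**Lemma 4.** Let $A$ have weight $T$. Suppose the weights outside $A$ are at most $1$ and their squares sum to at most $N/2$. Then, for $s>0$,
$$\mathbb P\big(\Phi(x')>4T/M+2s\big)\le2e^{-sM/100}.$$

*Proof.* Apply Lemma 3 outside $A$, with $\gamma=1/2$, $\kappa=1/12$ and $\theta=1/48$. We have $\Phi(x')\le Y/M+\Phi(x'')$, where $x''$ is the output of $G(x)-A$. Part (a) gives $\mathbb P(Y>4T+sM)\le e^{-sM/48}$.

Put $u=M/(2s)$. If $\Phi(x'')>s$, the components of $G(x)-A$ satisfy either $\sum_{y>u}y>sM$ or $\sum_{y\le u}y^2>M^2/2$. In both cases $\sum\min(y,y^2/u)\ge sM$. By (b), this has probability at most $\exp(-sM/48+sN/(6M))\le e^{-sM/100}$. ∎

Call $i$ *light* if $x_i<1/2$, and *heavy* otherwise. Call $x$ *regular* if:

- $\sigma_2=1+\eta$ with $\varepsilon/20\le\eta\le20\varepsilon$;
- the squares of the light weights sum to at most $N/2$;
- the weights exceeding $2$ sum to at most $8/\varepsilon$.

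A regular family has $1/4\le\sigma_3\le3$.

**Lemma 5.** Fix $\delta\in(0,1)$, and let $N$ be large. If $x$ is regular, then with probability at least $1-e^{-N^c}$ one output weight is within $\delta$ of $2\eta/(\varepsilon\sigma_3)$, and the squares of the others sum to at most $\delta$.

*Proof.* We use the encoding in [15]. Let the $\xi_i$ be independent exponentials with rates $x_i/N$. In a first-come-first-served queue, customer $i$ arrives at time $\xi_i$ and needs service time $x_i$. A customer $j$ who has not yet arrived does so during the service of $i$ with probability $1-e^{-x_ix_j/N}$, independently of the others. The queue therefore performs breadth-first search, and its busy periods have the law of the components.

Put $F_p(s)=\sum x_i^p\mathbf 1(\xi_i\le s)$ and $s_*=2\eta N/\sigma_3$, which lies between $cM$ and $CM$. For $s\le2s_*$, Taylor expansion gives
$$\mathbb EF_1(s)=s+\eta s(1-s/s_*)+O(\varepsilon^3N+\varepsilon^{-1}),\qquad\mathbb EF_2(s)=\sigma_3s+O(\varepsilon^2N+\varepsilon^{-2}).$$
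For $p=1,2$, the summands of $F_p$ are at most $(8/\varepsilon)^p$ and its variance is at most $3s(8/\varepsilon)^{2p-2}$. Apply Bernstein's inequality at integer times and use monotonicity. Outside probability $CN\exp(-c\varepsilon^3N/\ell^2)$, uniformly for $s\le2s_*$,
$$F_1(s)-s=\eta s(1-s/s_*)+O(\varepsilon^2N/\ell),\qquad F_2(s)=\sigma_3s+O(M/\ell).\tag{2}$$

Fix a small $\delta'>0$. The server is busy whenever $F_1(s)>s$, so one busy period covers $[\delta's_*,(1-\delta')s_*]$. It ends when $F_1(s)-s$ returns to its value just before the period began. By (2), this happens before $(1+\delta')s_*$. This period gives the required component. The earlier components have total weight at most $\delta's_*$.

The end of this period is a stopping time. The later periods are the components of a fresh graph on the remaining customers. By (2), this graph has
$$\sigma_2\le1+\eta-2(1-\delta')\eta+o(\varepsilon)\le1-\eta/2 .$$
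Apply Lemma 3(b) with $\gamma=\eta/2$, $\kappa=c\varepsilon$ and $u=M$. The squares of its component weights sum to more than $\delta'M^2$ with probability at most $\exp(C-c\delta'\varepsilon^3N)$. ∎

**Lemma 6.** If $x$ is regular and all weights are at most $2$, then
$$\mathbb EQ\le CM^2,\qquad\mathbb E\sum_{i\leftrightarrow j}x_ix_j\,\rho(i,j)\le CM^2\ell^3/\varepsilon .$$

*Proof.* There are at most $5N$ heavy vertices, with total weight at most $3N$. Lemma 4 with this set gives $\mathbb EQ^2\le N^C$. Lemma 5 and Cauchy–Schwarz then give the first bound.

Call a path between heavy vertices a *link* if its interior is light. The expected number of links of length $r$ is at most $18N2^{-r}$. Let $\mathcal L$ be the event that all links have length less than $h$. Put $J=\lceil\ell^3\rceil$. Fix a heavy vertex $k$, and let $V_r$ be the weight of the ball of radius $r$ about it.

*Step 1: long balls are not thin* (compare [16]). Start the branching process from weight $w$. It has a heavy individual in some generation $\ge r$, where $r\ge1$, with probability $1-e^{-wq_r}$. Here $q_r$ is decreasing, and
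$$q_1\le3+q_1/2,\qquad q_{r+1}=\frac1N\sum x_j(1-e^{-x_jq_r}).$$
Thus $q_r\le6$ and $q_{r+1}\le(1+\eta)q_r-cq_r^2$. While $q_r\ge C\varepsilon$, the reciprocal $1/q_r$ increases by at least $c$ per step. Hence $q_h\le C\varepsilon$.

Consequently, given the exploration up to a sphere of radius $r$ and weight at most $h$, the probability of a heavy vertex at distance in $[r+h,r+2h]$ is at most $1-c$.

If $V_{3Jh}\le Jh^2$, at least $2Jh$ spheres of radius at most $3Jh$ have weight at most $h$. Greedy selection gives $J$ such radii, which are stopping times spaced at least $2h$ apart. Suppose also that $\mathcal L$ holds and some heavy vertex is at finite distance at least $4Jh$ from $k$. Then each of the $J$ windows contains a heavy vertex. The probability that all these events occur is therefore at most $(1-c)^J$.

*Step 2: thick balls grow.* As in Sellke's construction [19], the ball weights can be realised as $V_0=x_k$ and
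$$V_{r+1}=x_k+\sum_{j\ne k}x_j\mathbf 1(\xi_j\le V_r)\ge F_1(V_r).$$
For $s\le\eta N/3$ we have $\mathbb EF_1(s)\ge(1+\eta/2)s$. By Bernstein's inequality, outside probability $Ne^{-cJ}$, we have $F_1(s)\ge(1+\eta/4)s$ for all $s\in[Jh^2,\eta N/3]$. In that case $V_{3Jh}>Jh^2$ implies $V_{4Jh}\ge\eta N/3$.

*Step 3: heavy pairs.* Outside probability $e^{-c\ell^3}$, the following all hold:

- $\mathcal L$ occurs;
- every component has weight at most $CM$;
- every heavy vertex at finite distance at least $4Jh$ from another heavy vertex has a $4Jh$-ball of weight at least $cM$.

A geodesic of length $D\ge8Jh$ between heavy vertices then carries at least $cD/(Jh)$ disjoint such balls. Hence $D\le r_*:=CJh$. The link estimate also gives $\mathbb P(5Nr<\rho(k,l)<\infty)\le CN2^{-r}$ for heavy $k,l$. Together these bounds imply
$$\sum_{r>r_*}r\,\mathbb P(\rho(k,l)=r)\le N^{-10}.\tag{3}$$

*Step 4: all pairs.* Distances at most $3r_*$ contribute at most $3r_*\mathbb EQ$. A longer geodesic is either entirely light, or has a first heavy vertex $k$ and a last heavy vertex $l$. In the second case, let its three pieces have lengths $s,r,s'$, and fix the two end pieces.

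The equality $\rho(k,l)=r$ then holds whatever the states of the vertex pairs along these two pieces. That event is independent of those pairs and has probability at most $\mathbb P(\rho(k,l)=r)$. Counting paths through light vertices bounds the remaining contribution by
$$N\sum_{r>3r_*}r2^{-r}+\sum_{k,l\text{ heavy}}x_kx_l\sum_{s+r+s'>3r_*}(s+r+s')\,2^{-s-s'}\,\mathbb P(\rho(k,l)=r).$$
In the last sum, either $r>r_*$ or $s+s'>2r_*$. By (3) the whole expression is at most $1$. ∎

## 3. Averaging over cells

For a cluster $\Gamma$, with its own distance and resistance, put
$$Z^+(\Gamma)=\sum_{u,v\in\Gamma}(1+\rho_\Gamma(u,v)),\qquad Z^-(\Gamma)=\sum_{u,v\in\Gamma}\frac1{1+R_\Gamma(u,v)}.$$

Let $i\leftrightarrow j$ in $G=G(x)$. Let $\mathcal B_{ij}$ be the set of vertices on self-avoiding paths from $i$ to $j$, with $\mathcal B_{ii}=\{i\}$. Removing $\mathcal B_{ij}$ splits the rest of the component into connected *bushes*. Each bush is adjacent to just one vertex of $\mathcal B_{ij}$. Indeed, for $i\neq j$ this set is the biconnected component containing an added edge $ij$.

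Delete each bush that is attached by a single edge, together with that edge. Add one pendant half-edge at $i$ and one at $j$. Let $m_o=m_o(i,j)$ be the number of half-edges now at the vertex $o$. Put $H_{ij}=1+\min(h,\rho(i,j))$, and define
$$W_o^+=\sum_{i\leftrightarrow j}x_ix_j\,\mathbf 1(o\text{ lies on a geodesic from }i\text{ to }j),$$
$$W_o^-=\sum_{i\leftrightarrow j}x_ix_j\,\mathbf 1\big(o\in\mathcal B_{ij},\ \rho(i,o)<H_{ij}\big)\,\frac{m_o^2}{H_{ij}^2}.$$

**Lemma 7.** Condition on the edges of level at most $n$ and on the contracted graph $G$ of an $(n+1)$-block. Every $(n+1)$-cluster $\Gamma$ in this block satisfies
$$\mathbb EZ^\pm(\Gamma)\le\sum_{o\subset\Gamma}\frac{W_o^\pm}{x_o^2}\,Z^\pm(o),$$
where $o$ ranges over $n$-clusters.

*Proof.* Fix $n$-clusters $i,j\subset\Gamma$, and choose $U\in i$ and $U'\in j$ independently and uniformly.

For $Z^+$, follow a geodesic of $G$ from $i$ to $j$. Then $1+\rho_\Gamma(U,U')$ is at most the sum of $1+\rho_o(\text{entry},\text{exit})$ over the visited cells $o$. Each term has mean $Z^+(o)/|o|^2$. Multiply by $|i||j|$ and sum over $i,j$.

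For $Z^-$, split every new edge at its midpoint, and attach the pendant half-edges at $U$ and $U'$. Give all half-edges resistance $1/2$. The resistance between the pendant tips is $1+R_\Gamma(U,U')$, and the deleted bushes do not affect it. With $H=H_{ij}$, prescribe the following potentials:

- $0$ and $H$ at the two pendant tips;
- $\min(H,\max(\rho(i,o),\rho(i,o')))$ at the midpoint of an edge between $o,o'\in\mathcal B_{ij}$;
- $\min(H,\rho(i,o))$ throughout each remaining bush at $o$, including the midpoints of its attaching edges.

At a cell $o\in\mathcal B_{ij}$ with $r=\rho(i,o)\ge H$, all tips have the same potential, so the cell needs no energy. If $r<H$, its tips have potential $r$ or $r+1$.

For a low tip $p$ and a high tip $q$, let $f_{pq}$ be the unit voltage on the cell with $f_{pq}(p)=0$ and $f_{pq}(q)=1$. Its energy has mean $Z^-(o)/|o|^2$, because the attachment points are independent and uniform. The function $r+\max_q\min_pf_{pq}$ has the prescribed values. Its energy is at most the sum of the energies of the $f_{pq}$.

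Dirichlet's principle now gives
$$\mathbb E\frac{H^2}{1+R_\Gamma(U,U')}\le\sum_{o\in\mathcal B_{ij},\ \rho(i,o)<H}m_o^2\,\frac{Z^-(o)}{|o|^2}.$$
Multiply by $|i||j|/H^2$ and sum. ∎

**Lemma 8.** For every family $x$ and vertex $o$,
$$\mathbb E\,\frac{W_o^\pm}{(1+x_o^2)^2(1+S(x'))^4}\le b\,x_o^2\tag{4}$$
with $b=N^2$. If $x$ with $o$ removed is regular and has weights at most $2$, then (4) holds with $b=b^\pm$, where
$$b^+=C\ell^3\varepsilon N,\qquad b^-=C\varepsilon^3N .$$

*Proof.* Let $G^\circ=G-o$, with distance $\rho^\circ$ and sum of squared component weights $Q^\circ$. Put $S^\circ=Q^\circ/M^2$, so that $S^\circ\le S(x')$.

*Arms.* An *arm* is one of the following:

- the trivial arm, with tip $o$, length $0$ and mass $1$;
- a pair $(u,i)$ connected in $G^\circ$, with tip $i$, length $1+\rho^\circ(u,i)$ and mass $x_ux_i/N$.

A nontrivial arm is *realised* by any edge $ou$, and the trivial arm needs no edge. The masses define a measure $\nu$ with total mass $|\nu|=1+Q^\circ/N\le N^a(1+S^\circ)$.

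If $o\in\mathcal B_{ij}$, there are arms with tips $i,j$, realised without a common edge, such that the first has length $\rho(i,o)$. This is clear if $o\in\{i,j\}$. Otherwise take the last edge of a geodesic from $i$ to $o$, and the edge by which a self-avoiding path from $i$ to $j$ leaves $o$. If these coincide, then $i\leftrightarrow j$ in $G^\circ$, and the edge by which the path enters $o$ realises the second arm.

Given $G^\circ$, the numbers $P_y$ of edges from $o$ to its components are independent Poisson$(x_oy/N)$ variables. The squares of their means sum to $x_o^2\varepsilon^2S^\circ$. We have
$$m_o\le\bar m:=4+2\,\#\{\text{loops at }o\}+\sum_yP_y\mathbf 1(P_y\ge2).$$
A Poisson variable $P$ of mean $p$ has $\mathbb E[P^2;P\ge2]\le2p^2$. Therefore
$$\mathbb E[(\bar m+4)^2\mid G^\circ]\le\Theta:=C(1+x_o^2)^2(1+S^\circ)^2 .$$
Adding two edges raises $\bar m$ by at most $4$. So, for any function $\psi\ge0$ of two arms that is determined by $G^\circ$, Mecke's formula gives
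$$\mathbb E\Big[\sum x_ix_j\,\bar m^2\,\psi\ \Big|\ G^\circ\Big]\le x_o^2\,\Theta\iint\psi\,d\nu\,d\nu.\tag{5}$$
The sum is over pairs of arms realised without a common edge, and $i,j$ are their tips. Taking $\psi=1$ proves (4) with $b=CN^{2a}\le N^2$.

Now assume the additional hypothesis, and let $\sigma_p$ refer to $G^\circ$. Note that $\sigma_2^{2h}\le C$.

*The bound $b^+$.* The terms with $i=o$ or $j=o$ have mean at most $2x_o^2\,\mathbb E|\nu|\le Cx_o^2\varepsilon^2N$. For any other term there are edges $ou,ov$, with $u\ne v$, such that
$$\rho^\circ(i,u)+2+\rho^\circ(v,j)\le\rho^\circ(i,j),$$
where the left side is finite. Let $E_{ijuv}$ denote this inequality, an event of $G^\circ$. On it, a new edge $uv$ added to $G^\circ$ would lie on every geodesic from $i$ to $j$. Mecke's formula in $G^\circ$ gives
$$\sum_{u\ne v}\frac{x_ux_v}N\,\mathbb P(E_{ijuv})\le2\,\mathbb E[\rho^\circ(i,j);\ \rho^\circ(i,j)<\infty].$$
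The edges $ou,ov$ are present with probability at most $x_o^2x_ux_v/N^2$. By Lemma 6, these terms contribute at most $C(x_o^2/N)M^2\ell^3/\varepsilon=Cx_o^2\ell^3\varepsilon N$.

*The bound $b^-$.* Put $D=\rho(i,j)$, and apply (5) to three classes of terms. In each case it suffices to bound $\mathbb E[(1+S^\circ)^{-1}\iint\psi\,d\nu\,d\nu]$.

(i) *$D\ge h$.* Take $\psi=h^{-2}\mathbf 1(\text{the first arm has length}\le h)$. Arms of length $r$ have expected mass at most $\sigma_2^r$. The contribution is at most $Ch^{-1}N^a\le C\varepsilon^3N$.

(ii) *$D<h$, and $o$ is on a geodesic.* The arms can be chosen with lengths $r+r'=D$ and with disjoint paths in $G^\circ$. Path counting bounds the contribution by $\sum_{r+r'<h}\sigma_2^{r+r'}(r+r'+1)^{-2}\le C\ell$.

(iii) *$D<h$, and $o$ is on no geodesic.* Both arms $(u,i)$ and $(v,j)$ are nontrivial, with $\rho^\circ(i,j)=D$ and $\rho^\circ(u,i)\le D$. First sum over $v$, using $N^{-1}\sum_{v\leftrightarrow j}x_v\le\varepsilon\sqrt{S^\circ}$.

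The vertices $i,j,u$ are joined by a tree with three legs, possibly of length zero. Two leg lengths sum to $D$, and the third is at most $D$. Counting paths from the branch point gives
$$\frac1N\sum_{i,j,u}x_ix_jx_u\,\mathbb P\big(\rho^\circ(i,j)=D,\ \rho^\circ(u,i)\le D\big)\le(D+1)^2\sigma_3\sigma_2^{2D}.$$
Multiply by $(D+1)^{-2}$ and sum over $D<h$. The contribution is at most $C\varepsilon h\le C$.

Since $\varepsilon^3N\ge\ell$, the three contributions sum to at most $b^-$. ∎

## 4. The critical trajectory

Let $S_n$ and $\Phi_n$ be the values of $S$ and $\Phi$ for the $n$-cluster weights in $\Lambda_n$. Let $X_n$ be the largest of these weights, and $T_n$ the sum of their cubes. Let $\mathcal G_n$ be generated by the edges of level at most $n$ in $\Lambda_n$.

Call $\Lambda_n$ *good* if $0.9\le X_n\le1.1$ and $S_n-X_n^2\le0.01$, and *bad* otherwise. Use the same terms for other blocks. A good block has $\Phi\le1.1$.

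For the moment let $\beta$ vary. The quantity
$$\lambda_n:=\mathbb ES_n=\beta N^{-a(n+1)}\,\mathbb E|K_n|$$
is continuous and strictly increasing in $\beta$. Consider the property
$$(\mathrm P_n):\qquad\lambda_n-1\in[\varepsilon/10,10\varepsilon],\qquad\mathbb P(\Lambda_n\text{ is bad})\le e^{-\ell^3},\qquad\mathbb Ee^{\Phi_n}\le e^{6/\varepsilon}.$$
Under $(\mathrm P_n)$, Cauchy–Schwarz shows that the bad event contributes $o(\varepsilon)$ to both $\mathbb ES_n$ and $\mathbb ET_n$. In particular, $0.7\le\mathbb ET_n\le1.4$. Put
$$\mu_n=\frac{2(\lambda_n-1)}{\varepsilon\,\mathbb ET_n}.$$
The *siblings* of $\Lambda_n$ are the other $n$-blocks in $\Lambda_{n+1}$.

**Lemma 9.** Assume $(\mathrm P_n)$.

(a) We have $\mathbb Ee^{\Phi_{n+1}}\le e^{6/\varepsilon}$. Moreover, $\zeta_n:=\Phi_{n+1}-4\Phi_n/M$ satisfies $\mathbb E[e^{\zeta_n}\mid\mathcal G_n]\le e^{6/\varepsilon}$.

(b) On $\{\Phi_n\le8/\varepsilon\}$, the following holds outside an event of $\mathcal G_n$-conditional probability at most $e^{-N^c}$. If all siblings are good, then the input of $\Lambda_{n+1}$ is regular with $\varepsilon/11\le\eta\le11\varepsilon$, and
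$$|X_{n+1}-\mu_n|\le0.01,\qquad S_{n+1}-X_{n+1}^2\le0.01.\tag{6}$$

(c) Unconditionally, (6) holds with probability at least $1-e^{-\ell^3}$.

*Proof.* (a) By Cauchy–Schwarz and Jensen's inequality,
$$\mathbb Ee^{4\Phi_n/M}\le e^{4.4/M}+e^{-\ell^3/2}e^{40/(\varepsilon M)}\le e^{5/M}.$$
Apply Lemma 4 to the union of the sets attaining $\Phi$ in the $N$ sub-blocks. Given the input, the mean of $e^{\Phi_{n+1}}$ is at most $2\prod e^{4\Phi/M}$, with the product over the sub-blocks. Both claims follow from independence, since $2e^{5N/M}\le e^{6/\varepsilon}$.

(b) Apply Hoeffding's inequality, with deviation $\varepsilon N/\ell$, to the siblings' copies of $S_n\mathbf 1_{\rm good}$ and $T_n\mathbf 1_{\rm good}$. The block $\Lambda_n$ itself has $S_n=O(\varepsilon^{-2})=o(\varepsilon N)$ and $T_n=O(\varepsilon^{-3})=o(N)$. So, outside the exceptional event, good siblings give a regular input with $\sigma_2=\lambda_n+o(\varepsilon)$ and $\sigma_3=\mathbb ET_n+o(1)$. Now use Lemma 5 with $\delta=0.001$.

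(c) Outside probability $N^2e^{-2\ell^3}+Ne^{-2/\varepsilon}$, at most one sub-block is bad and all have $\Phi\le8/\varepsilon$. Apply (b) with each sub-block in the role of $\Lambda_n$. ∎

The next proof uses nested parameter intervals, in the manner of Bleher and Sinai [4].

**Proposition 10.** At $\beta_c$, property $(\mathrm P_n)$ holds for every $n$, and (6) implies that $\Lambda_{n+1}$ is good.

*Proof.* Let $I_n$ be the set of $\beta$ with $\lambda_k-1\in[\varepsilon/10,10\varepsilon]$ for all $k\le n$. We prove by induction that:

- $(\mathrm P_n)$ holds on $I_n$;
- $I_n$ is a compact interval, at whose endpoints $\lambda_n-1$ equals $\varepsilon/10$ and $10\varepsilon$.

For $n=0$ there is a single weight $\sqrt{\lambda_0}$, and both statements are clear. On $I_n$, Lemma 9(a) and (c) give
$$(\mu_n-0.01)^2-o(1)\le\lambda_{n+1}\le(\mu_n+0.01)^2+0.01+o(1).$$
At the left endpoint, $\mu_n\le2/7$ and hence $\lambda_{n+1}<1/2$. At the right endpoint, $\mu_n\ge14$ and hence $\lambda_{n+1}>2$. So $I_{n+1}$ has the stated form. On $I_{n+1}$ the display forces $0.98\le\mu_n\le1.02$. Thus (6) implies goodness, and $(\mathrm P_{n+1})$ follows.

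It remains to show that $\beta_c\in I_n$. By (F2), $\lambda_m(\beta_c)$ is bounded away from $0$ and $\infty$. By monotonicity, it suffices to show that $\lambda_m\to0$ at the left endpoint and $\lambda_m\to\infty$ at the right endpoint.

Conditioning on $K_m$ and considering the last exit from it gives $\mathbb E|K_{m+1}|\le\mathbb E|K_m|+\lambda_m\mathbb E|K_{m+1}|$. Hence $\lambda_m<1/2$ implies $\lambda_{m+1}\le2N^{-a}\lambda_m$. This settles the left endpoint.

Suppose that $\mathbb P(X_m\ge z)\ge0.9$ for some $z\ge4$. With probability $1-o(1)$, at least $N/2$ sub-blocks of $\Lambda_{m+1}$ contain such a cluster. The graph on these clusters dominates an Erdős–Rényi graph of mean degree at least $7$. With probability $1-o(1)$, it has a component with at least $N/4$ vertices. Thus $\mathbb P(X_{m+1}\ge z/(4\varepsilon))\ge0.9$. At the right endpoint this iteration starts at $m=n+1$, so $\lambda_m\to\infty$. ∎

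From now on $\beta=\beta_c$. Call scale $k$ *perfect* if all $k$-blocks in $\Lambda_{k+1}$ are good and its input has $\varepsilon/11\le\eta\le11\varepsilon$. Such an input remains regular after any one vertex is removed, and its weights are at most $2$.

**Lemma 11.** For $n\ge1$, with probability at least $1-N^{-5n}$, at most $4n/\ell$ scales $k<n$ are imperfect and $\prod_{k\le n}(1+S_k)\le C^n$.

*Proof.* Put $\Psi_k=(\Phi_k-7/\varepsilon)^+$ and $\hat\zeta_k=(\zeta_k-6/\varepsilon)^+$. Then
$$\Psi_0=0,\qquad\Psi_{k+1}\le\Psi_k/2+\hat\zeta_k,\qquad\mathbb E[e^{\hat\zeta_k}\mid\mathcal G_k]\le2.$$
Outside probability $2^nN^{-6n}$, it follows that $\sum_{k\le n}\Psi_k\le12\ell n$. In that case at most $12\varepsilon\ell n\le n/\ell$ indices have $\Phi_k>8/\varepsilon$.

Say that $k$ *succeeds* if the siblings of $\Lambda_k$ are good, $\varepsilon/11\le\eta\le11\varepsilon$, and $\Lambda_{k+1}$ is good. On $\{\Phi_k\le8/\varepsilon\}$, the $\mathcal G_k$-conditional probability of failure is at most $e^{-\ell^3/2}$. So the probability of more than $n/\ell$ such failures is at most $2^ne^{-\ell^2n/2}$.

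Outside these two exceptional events, all but $2n/\ell$ indices $k<n$ succeed. Since $\Lambda_0$ is good, at most $2n/\ell$ of the blocks $\Lambda_0,\dots,\Lambda_n$ are bad, and at most $4n/\ell$ scales are imperfect.

Good blocks have $1+S_k\le3$. For the bad ones, sum the bound $\log(1+S_k)\le2\log(N+\Psi_k)\le2\ell+2\Psi_k/N$. ∎

**Proof of Theorem 2.** For $v\in\Lambda_n$ and $k<n$, put $\omega_k(v)=W_o^\pm/x_o^2$, where $o$ is the $k$-cluster of $v$.

Condition on the contracted graphs at all levels. The edge endpoints remain independent and uniform, because later contracted graphs depend on earlier edges only through the vertex sets of clusters. We can therefore iterate Lemma 7. As $Z^\pm=1$ on a single vertex, the conditional mean of $\sum_{\Gamma\subset\Lambda_n}Z^\pm(\Gamma)$, summed over $n$-clusters, is at most
$$\sum_{v\in\Lambda_n}\ \prod_{k<n}\omega_k(v).$$

Let $\mathcal A$ be the event in Lemma 11. Its translates by all $v\in\Lambda_n$ occur outside probability $N^{-4n}$. Also $\sum Z^\pm\le N^{3n}$ always. Hence
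$$\mathbb E\sum_\Gamma Z^\pm(\Gamma)\le1+N^n\,\mathbb E\Big[\prod_{k<n}\omega_k(0);\ \mathcal A\Big].$$

Put $b_k=b^\pm$ at perfect scales and $b_k=N^2$ otherwise. Reveal the edges level by level. Since the weight of $K_k$ has square at most $S_k$, Lemma 8 gives
$$\mathbb E\prod_{k<n}\frac{\omega_k(0)}{b_k(1+S_k)^2(1+S_{k+1})^4}\le1 .$$
On $\mathcal A$, the product of the denominators is at most $(Cb^\pm)^n$, because $N^{8n/\ell}=e^{8n}$. Thus $\mathbb E\sum Z^\pm\le1+(CNb^\pm)^n$.

Divide by $\mathbb E\sum_\Gamma|\Gamma|^2=N^n\mathbb E|K_n|\asymp M^{2n}$. By translation invariance, the quotients are the two expectations in the theorem. Finally, $Nb^+/M^2=C\ell^3/\varepsilon$ and $Nb^-/M^2=C\varepsilon$. ∎

## 5. The incipient infinite cluster

By (F1), for all $m$, $u$ and $z$,
$$\sum_{v\in\Lambda_m}\tau(v,u)\lesssim N^{am},\qquad\sum_{v\in\Lambda_m}\tau(v,z)\lesssim N^m\tau(0,z).\tag{7}$$

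Suppose $0\leftrightarrow z$ holds after an edge $uv$ is added. Then one of $0,u,v$ was already connected to $z$. By Mecke's formula and (7), the $\mathbb P_z$-expected number of level-$m$ edges at $u$ is therefore $\lesssim N^{-am}$ whenever $\|z\|>\|u\|$.

So the neighbour set of each vertex is tight among finite sets. Every IIC measure is thus supported on locally finite graphs. Along the defining subsequence, graph balls about $0$ converge in law.

On the simple graph, put
$$\mathcal E(f)=\sum_{\{u,v\}\text{ open}}(f(u)-f(v))^2,\qquad\|f\|^2=\sum_vf(v)^2\deg v .$$

**Lemma 12.** Uniformly in $z\notin\Lambda_n$, both of the following hold outside an event of $\mathbb P_z$-probability $\lesssim n^{-2}$.

(a) The graph ball of radius $2n^2A_+^n$ about $0$ has at least $n^{-4}M^n/2$ vertices.

(b) Some finitely supported $f$ has $f(0)=1$, $\mathcal E(f)\le2n^8A_-^n$ and $\|f\|^2\le4n^4M^n$.

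*Proof.* We may assume that $n$ is large. We work in the multigraph, which can only increase energies and degrees. Put $w(v)=\sum_{m>n}\beta_m\mathbf 1(v\in\Lambda_m)$. By (7),
$$\sum_vw(v)\lesssim N^{-an},\qquad\sum_vw(v)\tau(v,u)\lesssim N^{-n},\qquad\sum_vw(v)\tau(v,z)\lesssim N^{-an}\tau(0,z).\tag{8}$$

*Step 1: the cluster $K_n$.* Condition on $K_n$ with its edges. The graph induced on its complement is unconditioned. Call its components *outer*. The number of edges from $K_n$ to $v\notin K_n$ is Poisson with mean $|K_n|w(v)$.

The last exit from $K_n$ and (8) give $\mathbb P(0\leftrightarrow z\mid K_n)\lesssim|K_n|N^{-an}\tau(0,z)$. By (F2),
$$\mathbb P_z(K_n\in\cdot)\lesssim\mathbb P_n^*(K_n\in\cdot).\tag{9}$$

Write $e(\Gamma)$ for the number of edges of $\Gamma$. In an exploration, each vertex reveals at most a Poisson number of new edges, with bounded mean. Hence, for some $C_N$, we have $\mathbb P(|K|\le k,\ e(K)>C_Nk)\le e^{-k}$, and likewise for $K_n$. With (F2), this gives
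$$\mathbb P(e(K)>k)\lesssim k^{-(1-a)/(1+a)},\qquad\mathbb E\min(1+e(K),k)\lesssim k^{2a/(1+a)}.\tag{10}$$

Let $\Omega_n$ be the event that:

- $n^{-4}M^n\le|K_n|\le n^2M^n$ and $e(K_n)\le n^3M^n$;
- the average of $\rho_n(0,v)$ over $v\in K_n$ is at most $n^2A_+^n$;
- the average of $(1+R_n(0,v))^{-1}$ over $v\in K_n$ is at most $n^2A_-^n$.

By (10), $\mathbb P_n^*(|K_n|\le sM^n)\lesssim s^{2a/(1+a)}\le s^{1/2}$ for $s\le1$. The other conditions follow from (F2), the edge-count bound, Theorem 2 and Markov's inequality. By (9), $\mathbb P_z(\Omega_n^c)\lesssim n^{-2}$. Statement (a) holds on $\Omega_n$.

*Step 2: edges towards $z$.* By (7), $(m_{\Lambda_m}-1)^2/e\le\sum_{u,v\in\Lambda_m}\tau(u,v)\lesssim M^{2m}$. So (F3) gives
$$\mathbb E|K(z)\cap\Lambda_m|^2\lesssim M^m\,\mathbb E|K(z)\cap\Lambda_m|\lesssim M^mN^m\tau(0,z).$$
Let $\Pi_z$ count the edges from $K_n$ to the outer component of $z$. That component is stochastically dominated by $K(z)$. By Minkowski's inequality and (F2),
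$$\mathbb E[\Pi_z(\Pi_z-1)]\lesssim\mathbb E|K_n|^2\Big(\sum_{m>n}\beta_m(MN)^{m/2}\Big)^2\tau(0,z)\lesssim\tau(0,z).$$
Since $\{0\leftrightarrow z\}=\{\Pi_z\ge1\}$, we get $\mathbb E_z\Pi_z\lesssim1$.

*Step 3: the other edges.* Call an outer component *harmless* if it is joined to $K_n$ by exactly one edge, avoids $z$, and has at most $M^n$ edges. Consider the edges of level above $n$ that touch $K_n$ and do not lead to harmless components. Call their endpoints in $K_n$ *ports*, and let $\Pi$ count the ports with multiplicity.

Condition on $K_n$, the outer component of $z$, and the edges joining them. This determines whether $0\leftrightarrow z$. The graph on the remaining vertices and the other higher-level edges at $K_n$ are unconditioned. By (8) and (10), the conditional means satisfy the following bounds.

- The number of edges to other outer components with more than $M^n$ edges has mean $\lesssim|K_n|N^{-an}\varepsilon^n=|K_n|/M^n$.
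- The number of ordered pairs of edges to the same other outer component has mean $\lesssim|K_n|^2N^{-an}N^{-n}=|K_n|^2/M^{2n}$.
- The number of higher-level edges inside $K_n$ has mean $\lesssim|K_n|^2/M^{2n}$.
- The number $e_*$ of edges in or attaching harmless components has mean $\lesssim|K_n|N^{-an}N^{an}=|K_n|$.

Hence $\mathbb E_z[\Pi;\Omega_n]\lesssim n^4$ and $\mathbb E_z[e_*;\Omega_n]\lesssim n^2M^n$.

*Step 4: the test function.* Reveal everything except the endpoints in $K_n$ of edges of level above $n$. This determines $\Pi$ and the event $\{0\leftrightarrow z\}$. The ports remain independent and uniform in $K_n$. Therefore
$$\mathbb E_z\Big[\sum_{\text{ports }v}\frac1{1+R_n(0,v)};\ \Omega_n\Big]\lesssim n^6A_-^n .$$
Outside probability $\lesssim n^{-2}$, the event $\Omega_n$ holds, the sum is at most $n^8A_-^n\le1/2$, and $e_*\le n^4M^n$. In particular, $R_n(0,v)\ge1$ at every port.

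For each port $v$, let $f_v$ be the unit voltage on $K_n$ with $f_v(0)=1$ and $f_v(v)=0$. Put $f=\min_vf_v$ on $K_n$. Extend $f$ to each harmless component by its value at the attachment point, and by $0$ elsewhere. Then
$$\mathcal E(f)\le\sum_{\text{ports }v}R_n(0,v)^{-1}\le2n^8A_-^n,\qquad\|f\|^2\le2\big(e(K_n)+e_*\big)\le4n^4M^n.\qquad∎$$

**Proof of Theorem 1.** Write $p_t(0,0)=\int_{-1}^1\lambda^t\,d\pi(\lambda)$ using the spectral theorem. For $s>0$ put
$$g(s)=\sum_{t\ge0}(1+s)^{-t-1}p_t(0,0)=\int\frac{d\pi(\lambda)}{s+1-\lambda}.$$
Cauchy–Schwarz gives $f(0)^2\le g(s)\,(\mathcal E(f)+s\|f\|^2)$. So Lemma 12(b) implies
$$g\big((A_-/M)^n\big)\ge\frac1{6n^8A_-^n}.\tag{11}$$

For fixed $s$, $g(s)$ is a uniform limit of functions of graph balls. The probability bounds for Lemma 12(a) and for (11) therefore pass to any IIC measure. By Borel–Cantelli, almost surely both statements hold for all large $n$. In particular, the cluster is infinite.

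Put
$$\gamma_+=\frac{\log A_+}{\log(A_+M)},\qquad\gamma_-=\frac{\log(1/A_-)}{\log(M/A_-)}.$$
Since $M/\varepsilon=N$, both equal $(1-a)/2+O(\log\ell/\ell)$.

*Upper bound on $p_{2t}$.* We use the argument of [3]. Suppose the ball of radius $r$ has at least $V$ vertices. Let $f=p_{2t}(0,\cdot)+p_{2t+1}(0,\cdot)$. Since $\sum_vf(v)\deg v=2$, some vertex of the ball has $f\le2/V$. Also
$$\mathcal E(f)=\int\lambda^{2t}(1-\lambda^2)\cdot\lambda^{2t}(1+\lambda)\,d\pi\le f(0)/t .$$
Cauchy–Schwarz along a path gives $f(0)\le2/V+\sqrt{rf(0)/t}$. Hence
$$p_{2t}(0,0)\le f(0)\le4/V+r/t .$$
Choose $n$ with $(A_+M)^n\le t<(A_+M)^{n+1}$, and use Lemma 12(a). As $t\to\infty$,
$$p_{2t}(0,0)\le t^{-(1-\gamma_+)+o(1)}.\tag{12}$$

*Lower bound on $p_{2t}$.* By (11) and monotonicity, $g(s)\ge s^{-\gamma_-+o(1)}$ as $s\downarrow0$. We have $p_j(0,0)\le p_{2t}(0,0)$ for $j\ge2t$. So (12) gives
$$g(s)\le t^{\gamma_++o(1)}+p_{2t}(0,0)/s .$$
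Take $s=t^{-q}$ with $q>\gamma_+/\gamma_-$. The first term is then negligible, and $p_{2t}(0,0)\ge t^{-q(1-\gamma_-)+o(1)}$.

Letting $q\downarrow\gamma_+/\gamma_-$, we conclude that both limits in Theorem 1 lie in the interval
$$\Big[\,2(1-\gamma_+),\ \ 2(1-\gamma_-)\frac{\gamma_+}{\gamma_-}\,\Big].$$
Both endpoints equal $1+a+O(\log\log N/\log N)$. ∎

## References

1. S. Alexander, R. Orbach, *Density of states on fractals: "fractons"*, J. Physique Lett. 43 (1982).
2. A. Aharony, D. Stauffer, *Possible breakdown of the Alexander–Orbach rule at low dimensionalities*, Phys. Rev. Lett. 52 (1984).
3. M. Barlow, T. Coulhon, T. Kumagai, *Characterization of sub-Gaussian heat kernel estimates on strongly recurrent graphs*, Comm. Pure Appl. Math. 58 (2005).
4. P. Bleher, Ya. Sinai, *Investigation of the critical point in models of the type of Dyson's hierarchical models*, Comm. Math. Phys. 33 (1973).
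5. D. Dawson, L. Gorostiza, *Percolation in a hierarchical random graph*, Commun. Stoch. Anal. 1 (2007).
6. I. Đanković, M. Markering, J. Miller, Y. Yuan, *The scaling limit of random walk and the intrinsic metric on planar critical percolation*, arXiv:2604.14122.
7. R. Fitzner, R. van der Hofstad, *Mean-field behavior for nearest-neighbor percolation in $d>10$*, Electron. J. Probab. 22 (2017).
8. B. Hambly, T. Kumagai, *Diffusion on the scaling limit of the critical percolation cluster in the diamond hierarchical lattice*, Comm. Math. Phys. 295 (2010).
9. M. Heydenreich, R. van der Hofstad, T. Hulshof, *Random walk on the high-dimensional IIC*, arXiv:1207.7230.
10. R. van der Hofstad, A. Járai, *The incipient infinite cluster for high-dimensional unoriented percolation*, J. Stat. Phys. 114 (2004).
11. T. Hutchcroft, *Power-law bounds for critical long-range percolation below the upper-critical dimension*, arXiv:2008.11197.
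12. T. Hutchcroft, *The critical two-point function for long-range percolation on the hierarchical lattice*, arXiv:2103.17013.
13. T. Hutchcroft, *Critical cluster volumes in hierarchical percolation*, arXiv:2211.05686.
14. G. Kozma, A. Nachmias, *The Alexander–Orbach conjecture holds in high dimensions*, Invent. Math. 178 (2009).
15. V. Limic, *The eternal multiplicative coalescent encoding via excursions of Lévy-type processes*, Bernoulli 25 (2019).
16. A. Nachmias, Y. Peres, *Critical random graphs: diameter and mixing time*, Ann. Probab. 36 (2008).
17. Z. Neroli, *Iterated Graph Systems (I): random walks and diffusion limits*, arXiv:2603.13798.
18. Z. Neroli, *Iterated Graph Systems (III): Alexander–Orbach conjecture on hierarchical lattices*, arXiv:2610.16875.
19. T. Sellke, *On the asymptotic distribution of the size of a stochastic epidemic*, J. Appl. Probab. 20 (1983).
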